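\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\uu}{\mathbf u}

\begin{document}

\title[Fixed points on Poisson manifolds]{Fixed points of Hamiltonian diffeomorphisms of Poisson manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A diffeomorphism of a Poisson manifold $(M,\Pi)$ is called Hamiltonian if it is the time-one map of a time-dependent Hamiltonian flow. We prove that if $M$ is closed, such a map has a fixed point in the closure of every symplectic leaf. Nothing is assumed about $\Pi$: it may be singular, and it need not have a compact leaf. We then consider closed unions of leaves of equal dimension, such as a regular Poisson manifold or the critical hypersurface of a $b^m$-symplectic manifold. On such a set either some leaf contains a continuum of fixed points, or every leaf contains fixed points within a bounded distance of each of its points. In the absence of such a continuum we also prove Arnold's lower bound by Betti numbers, in a local form, on every semipositive leaf, compact or not, whose fixed points are nondegenerate.
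\end{abstract}

\maketitle

\section{Introduction}

A Poisson manifold $(M,\Pi)$ is partitioned into symplectic leaves, and the flow $\varphi_t$ of a smooth time-dependent Hamiltonian $H_t$ preserves each of them. We call $\varphi=\varphi_1$ a \emph{Hamiltonian diffeomorphism}. If $M$ is closed and $\Pi$ is symplectic, then $\varphi$ has fixed points, and if they are nondegenerate their number is at least the sum of the Betti numbers of $M$. This is the homological Arnold conjecture, proved by Floer \cite{floer} for monotone manifolds and in general by Fukaya and Ono \cite{FO} and Liu and Tian \cite{LT}. For other Poisson structures this theorem applies to the compact leaves, but there may be none.

One way around the difficulty is to approximate $\Pi$ by symplectic structures. Guillemin, Miranda and Weitsman \cite{GMW} showed that this is possible for $b^m$-symplectic structures with $m$ even. Brugu\'es, Miranda and Oms \cite{BMO} used desingularization to prove Arnold-type bounds for a class of singular Hamiltonians on $b^m$-symplectic manifolds. Such methods need a closed symplectic manifold to compare with, and so they say nothing about, for instance, a Poisson structure in odd dimension. Holomorphic curves have been used on noncompact leaves for other purposes, notably by del Pino and Presas \cite{dPP} for foliations with contact leaves and by Gironella, Niederkr\"uger and Toussaint \cite{GNT} for symplectic foliations. For arbitrary Poisson structures the closest result known to us is the nondegeneracy of the Hofer norm, due to Joksimovi\'c and M\u{a}rcu\c{t} \cite{JM}.

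The aim of this paper is a fixed point theorem that holds on all closed Poisson manifolds. We call a fixed point \emph{contractible} if its orbit under $\varphi_t$ is contractible in its leaf. A \emph{continuum} is a compact connected set with more than one point. Distances are measured along the leaves. We prove the following (Theorems \ref{thm:net}, \ref{thm:existence} and \ref{thm:betti}).

\begin{theorem*}
Let $\varphi$ be a Hamiltonian diffeomorphism of a closed Poisson manifold $M$.
\begin{itemize}
\item The closure of every symplectic leaf contains a fixed point of $\varphi$.
\item Let $K\subset M$ be a closed union of leaves of equal dimension, none of which contains a continuum of fixed points. Then there is a constant $R$ such that every ball of radius $R$ in every leaf of $K$ contains a contractible fixed point.
\item Suppose in addition that a leaf $L\subset K$ is semipositive and that its contractible fixed points are nondegenerate. Then for every compact domain $D\subset L$, the number of contractible fixed points within distance $R$ of $D$ is at least the rank of $H_*(D;\Z_2)\to H_*(L;\Z_2)$.
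\end{itemize}
\end{theorem*}

In particular, a Hamiltonian diffeomorphism of a closed regular Poisson manifold of positive corank always has uncountably many fixed points. The third statement gives at least $\sum_i\dim H_i(L;\Z_2)$ fixed points on $L$, whether this sum is finite or not. Semipositivity is automatic for leaves of dimension at most six. The examples in Section \ref{sec:bm} show that the closure in the first statement and the hypothesis on continua in the second cannot be omitted.

Our tools are Gromov's graph construction \cite{gromov}, Floer's equation with a cut-off Hamiltonian term, and the spheres and caps of Piunikhin, Salamon and Schwarz \cite{PSS}. On a noncompact leaf the obstacle is that solutions may drift off to infinity as their length grows. The main point of the paper is Proposition \ref{prop:diameter}, which shows that such a drift produces a continuum of fixed points on some other leaf.

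The first two statements use the Gromov--Witten invariants of geometrically bounded manifolds constructed by Lu \cite{Lu}. The third uses only classical transversality and gluing, and we do not prove it without semipositivity. We also do not treat the Hamiltonians with poles studied in \cite{BMO}.

\section{Preliminaries}

Throughout, $M$ is closed and $H\colon S^1\times M\to\R$ is smooth, with $S^1=\R/\Z$. Periodicity in time can always be arranged by reparametrization. On a leaf with symplectic form $\omega$ we use the convention $\iota_{X_H}\omega=dH$. We put $E_0=2\max|H|$.

\subsection{Leaves of equal dimension}

A subset of $M$ is \emph{saturated} if it is a union of leaves. A \emph{minimal set} is a nonempty closed saturated set containing no smaller one.

\begin{lemma}\label{lem:minimal}
The closure of every leaf contains a minimal set, and all the leaves of a minimal set have the same dimension.
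\end{lemma}

\begin{proof}
The leaves are the orbits of the group of Hamiltonian diffeomorphisms, so the closure of a leaf is saturated. By compactness and Zorn's lemma it contains a minimal set $K$. The points of $K$ at which the rank of $\Pi$ is smallest form a nonempty closed saturated set, which must be all of $K$.
\end{proof}

From now on $K$ is a nonempty closed saturated set whose leaves all have dimension $2n$. If $n=0$ every point of $K$ is fixed, so we assume $n\ge1$.

By Weinstein's splitting theorem \cite{weinstein}, each point of $K$ has a neighborhood $B\times N$ in $M$, with $B\subset\R^{2n}$ a ball, on which $\Pi$ is the sum of the standard structure on $B$ and a Poisson structure $\Pi_N$ on $N$. At a point $(x,y)\in K$ the rank of $\Pi$ is $2n$, so $\Pi_N(y)=0$ and $B\times\{y\}$ is an open subset of a leaf. Hence
\[
K\cap(B\times N)=B\times T
\]
for a closed set $T\subset N$. We call the sets $B\times\{y\}$, $y\in T$, \emph{plaques}. We fix a finite cover of $K$ by such charts, shrunk so that each is relatively compact in a larger one.

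Choose a Riemannian metric on $M$. By polar decomposition it determines on each leaf $(L,\omega)$ of $K$ a compatible almost complex structure $J$. We give $L$ the metric $\omega(\cdot,J\cdot)$ and write $d$ for its distance function. On a plaque $B\times\{y\}$, the coefficients of this metric, of $J$ and of $H$ are restrictions of smooth functions of $(x,y)$. Therefore the following hold, with constants that do not depend on the leaf.
\begin{itemize}
\item $L$ is complete and has bounded geometry: its injectivity radius is bounded below, and its curvature, $J$ and $H$ are bounded with all their derivatives.
\item There is $r_0\in(0,1]$ such that every ball of radius $r_0$ in $L$ lies in a plaque. On plaques the metric is uniformly equivalent to the Euclidean one.
\item There is $\Lambda\geq1$ such that $\varphi_t$ and $\varphi_t^{-1}$ are $\Lambda$-Lipschitz on $L$ for $0\le t\le1$.
\end{itemize}

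\subsection{Almost fixed points}

For $x\in K$ let $\Delta(x)=d(x,\varphi(x))$, and let $F_\delta=\{x\in K:\Delta(x)\le\delta\}$. A \emph{$\delta$-chain} is a finite sequence of points of one leaf in which consecutive points are at distance at most $\delta$.

\begin{lemma}\label{lem:chains}
Suppose that no leaf of $K$ contains a continuum of fixed points. Then there is $\delta>0$ such that every $\delta$-chain in $F_\delta$ has diameter at most $1$.
\end{lemma}

\begin{proof}
If not, then for every $i$ there is a $(1/i)$-chain in $F_{1/i}$ that leaves the ball of radius $r_0/2$ about its first point. Let $C_i$ be this chain, stopped at its first point outside that ball. For large $i$ it lies in a plaque.

After passing to a subsequence, these plaques $B\times\{y_i\}$ belong to one chart, $y_i\to y$, and the sets $C_i$ converge in the Hausdorff sense to a compact set $C\subset\overline B\times\{y\}$. The set $C$ lies in a leaf of $K$. It is connected because the steps of $C_i$ tend to zero. It has more than one point because the Euclidean distance between the ends of $C_i$ is bounded below. Finally, it consists of fixed points, since $\varphi$ is continuous on $M$ and moves the points of $C_i$ by at most $1/i$. This contradicts the hypothesis.
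\end{proof}

\subsection{Floer's equation on the sphere}

Write $S^2=(\R\times S^1)\cup\{\pm\infty\}$, with complex coordinate $s+it$ on the cylinder. Fix a smooth nondecreasing function $b\colon\R\to[0,1]$ with $b=0$ for $s\le-1$ and $b=1$ for $s\ge0$. For $\rho\ge-2$ put
\[
\beta_\rho(s)=b(s)\,b(\rho-s).
\]
Then $\beta_{-2}=0$, $\beta_\rho=1$ on $[0,\rho]$, and $\int|\beta_\rho'|\le2$. For a leaf $L\subset K$ we consider smooth maps $u\colon S^2\to L$ satisfying
\begin{equation}\label{eq:floer}
\partial_su+J(u)\bigl(\partial_tu-\beta_\rho(s)X_{H_t}(u)\bigr)=0 .
\end{equation}

\begin{definition}
A \emph{stable solution} $\uu$ is a solution $u$ of (\ref{eq:floer}) together with finitely many trees of $J$-holomorphic spheres $v_j$ attached to it. Its area and its energy are
\[
\omega(\uu)=\int u^*\omega+\sum_j\int v_j^*\omega,\qquad
E(\uu)=\int|\partial_su|^2\,ds\,dt+\sum_j\int v_j^*\omega .
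\]
\end{definition}

We recall Gromov's description of these objects. Put $G(s,t,x)=\beta_\rho(s)H_t(x)$. Let $\widetilde J$ be the almost complex structure on $L\times S^2$ which equals $J$ on the fibers $L\times\{z\}$ and sends $\partial_s$ to $\partial_t+X_G$. A map $u$ solves (\ref{eq:floer}) exactly when its graph is $\widetilde J$-holomorphic. For an area form $\kappa$ on $S^2$ let
\[
\Omega=\omega+d(G\,dt)+\kappa .
\]
The vectors $\partial_s$ and $\partial_t+X_G$ are $\Omega$-orthogonal to the fibers, and $\Omega$ takes on them the value $\partial_sG+\kappa(\partial_s,\partial_t)$. So $\Omega$ is symplectic and compatible with $\widetilde J$ as soon as $\kappa(\partial_s,\partial_t)>|\partial_sG|$. On the graph of a solution,
\begin{equation}\label{eq:graph}
\Omega=\bigl(|\partial_su|^2+\partial_sG\bigr)\,ds\wedge dt+\kappa .
\end{equation}
Integrating (\ref{eq:graph}) over $S^2$ gives
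\begin{equation}\label{eq:energy}
E(\uu)=\omega(\uu)-\int\beta_\rho'(s)H_t(u)\,ds\,dt\ \le\ \omega(\uu)+E_0 .
\end{equation}

Now let $C$ be a genus zero stable $\widetilde J$-holomorphic curve in the class $[\mathrm{pt}\times S^2]$. The projection to $S^2$ is holomorphic and has degree one on $C$. So one component of $C$ is a graph and the others lie in fibers. Thus $C$ is the graph of a stable solution of area zero. Such curves are supplied by the following special case of the results of \cite{Lu}.

\begin{theorem}[Lu]\label{thm:lu}
Let $(L,\omega,J)$ be a symplectic manifold with a compatible almost complex structure whose metric is complete and has bounded geometry. Let $\kappa$ be an area form on $S^2$. Let $\widetilde J$ be an almost complex structure on $L\times S^2$ which is compatible with $\omega+\kappa$ and equals the product structure outside a compact set. Then every point of $L\times S^2$ lies on a genus zero stable $\widetilde J$-holomorphic curve in the class $[\mathrm{pt}\times S^2]$.
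\end{theorem}

Indeed, for the product structure there is exactly one such curve through a given point, and it is regular. The corresponding Gromov--Witten invariant is therefore $1$, and it is unchanged by a compactly supported change of the almost complex structure. If $\dim L\le4$, or if $\omega$ vanishes on $\pi_2(L)$, the classical methods of \cite{MS} suffice here.

\section{Existence of fixed points}

\begin{theorem}\label{thm:net}
Let $K$ be a closed union of leaves of equal dimension, none of which contains a continuum of fixed points of $\varphi$. Then there is $R$ such that every closed ball of radius $R$ in every leaf of $K$ contains a contractible fixed point.
\end{theorem}

This has the following consequences.

\begin{theorem}\label{thm:existence}
Let $\varphi$ be a Hamiltonian diffeomorphism of a closed Poisson manifold $M$.
\begin{enumerate}
\item[a)] The closure of every leaf contains a fixed point.
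\item[b)] A closed union $K$ of leaves of equal dimension contains infinitely many fixed points, unless it is a finite union of compact leaves. If $K$ has uncountably many leaves, it contains uncountably many fixed points.
\item[c)] If $\varphi$ has finitely many fixed points, then $M$ has finitely many minimal sets and each of them is a compact leaf.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $K$ be a nonempty closed union of leaves of equal dimension. If a leaf of $K$ contains a continuum of fixed points, then $K$ contains uncountably many. Otherwise Theorem \ref{thm:net} gives a fixed point on every leaf of $K$. It gives infinitely many on every noncompact leaf, because such a leaf is complete and hence unbounded. This proves b), and shows that $K$ always contains a fixed point. Parts a) and c) now follow from Lemma \ref{lem:minimal}, since distinct minimal sets are disjoint.
\end{proof}

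Part c) reduces the question of a lower bound for the total number of fixed points to the symplectic case. Either the number is infinite, or the minimal sets are finitely many closed symplectic manifolds, and the classical theorem applies to each of them.

We now prove Theorem \ref{thm:net}, in three steps.

\subsection{A local bound}

Call a \emph{piece} of $S^2$ either of the discs $\{s\le0\}$ and $\{s\ge\rho\}$, or an annulus $[j,j+1]\times S^1$ with $j$ an integer and $0\le j\le\rho$. The pieces cover $S^2$. The \emph{part of $\uu$ over a piece} is the image of the piece under $u$, together with the trees attached at its points.

\begin{lemma}\label{lem:local}
There is a constant $R_1$, independent of $\rho$ and of the leaf, such that the part over any piece of any stable solution with $E(\uu)\le E_0+1$ has diameter at most $R_1$. The same constant works if $H$ is replaced by $\chi H$, where $\chi\colon L\to[0,1]$ is smooth and $|d\chi|\le1$.
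\end{lemma}

\begin{proof}
Let $\Sigma$ be the piece enlarged by $1$ in the $s$-direction. Up to translation there are only three possibilities for $\Sigma$. On each of them fix a metric, and an area form $\kappa$ with $\kappa(\partial_s,\partial_t)\ge1+|\partial_sG|$ over the support of $\beta_\rho$. These can be chosen independently of $\rho$, $L$ and $\chi$. Give $L\times\Sigma$ the product metric. Then $\Omega$ and $\widetilde J$ are bounded and $\Omega$ tames $\widetilde J$ uniformly, with constants that depend only on the geometry of the leaves and on the $C^1$-norm of $H$.

By (\ref{eq:graph}), the graph of $\uu$ over $\Sigma$ has $\Omega$-area at most a constant $A$. By the monotonicity lemma \cite[Proposition 4.3.1]{sikorav}, there are uniform constants $r,c>0$ such that every ball of radius $r$ centered at a point of the graph over the piece contains $\Omega$-area at least $c$ of the graph. So at most $A/c$ of these balls are pairwise disjoint. The graph over the piece is connected, so its diameter is at most $4r(A/c+1)$.
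\end{proof}

\begin{proposition}\label{prop:exist}
For every $\rho\ge0$ and every point $p$ of a leaf $L\subset K$ there is a stable solution in $L$ of area zero whose image contains $p$.
\end{proposition}

\begin{proof}
Choose a compactly supported $\chi$ as in Lemma \ref{lem:local} which equals $1$ on the ball of radius $(\rho+3)R_1+1$ about $p$. Form $G$, $\widetilde J$ and $\Omega$ using $\chi H$, with $\kappa$ large. The forms $\omega+\tau\,d(G\,dt)+\kappa$, $0\le\tau\le1$, are symplectic, and $G\,dt$ has compact support. By Moser's argument a compactly supported isotopy carries $\Omega$ to $\omega+\kappa$. So Theorem \ref{thm:lu} applies, and gives a stable solution for $\chi H$ of area zero through $p$.

By (\ref{eq:energy}) its energy is at most $E_0$. There are at most $\rho+3$ pieces, so by Lemma \ref{lem:local} its diameter is at most $(\rho+3)R_1$. It therefore lies in the interior of the set where $\chi=1$, and is a stable solution for $H$.
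\end{proof}

\subsection{A bound independent of the length}

The diameter bound just used grows with $\rho$. The hypothesis on continua removes this growth.

\begin{proposition}\label{prop:diameter}
Suppose that no leaf of $K$ contains a continuum of fixed points. Then there is a constant $R$, independent of $\rho$ and of the leaf, such that every stable solution with $E(\uu)\le E_0+1$ has diameter at most $R$.
\end{proposition}

\begin{proof}
Put $E=E_0+1$ and let $\delta$ be as in Lemma \ref{lem:chains}. If $\rho\le0$ the two discs cover $S^2$ and Lemma \ref{lem:local} suffices, so assume $\rho>0$. For $0\le s\le\rho$ and $0\le t\le1$ put
\[
e(s)=\int_0^1|\partial_su(s,t)|^2\,dt,\qquad w(s,t)=\varphi_t^{-1}\bigl(u(s,t)\bigr).
\]
Then $\int_0^\rho e(s)\,ds\le E$. Since $|\partial_tu-X_H|=|\partial_su|$ in this range, we have
\[
|\partial_sw|\le\Lambda|\partial_su|,\qquad|\partial_tw|\le\Lambda|\partial_su| .
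\]
Moreover $\varphi(w(s,1))=u(s,1)=u(s,0)=w(s,0)$. Hence, for every $t$,
\begin{equation}\label{eq:disp}
\begin{aligned}
\Delta\bigl(w(s,t)\bigr)&\le d\bigl(w(s,t),w(s,0)\bigr)+d\bigl(\varphi(w(s,1)),\varphi(w(s,t))\bigr)\\
&\le2\Lambda^2\sqrt{e(s)} .
\end{aligned}
\end{equation}

By Fubini's theorem there is $t_0$ with $\int_0^\rho|\partial_su(s,t_0)|^2\,ds\le E$. Consider the path $\gamma(s)=w(s,t_0)$ and the relatively open set
\[
O=\{s\in[0,\rho]:\gamma(s)\notin F_\delta\}.
\]
By (\ref{eq:disp}) we have $e(s)>\delta^2/4\Lambda^4$ on $O$, so the measure $|O|$ is at most $4\Lambda^4E/\delta^2$. By the Cauchy--Schwarz inequality the length of $\gamma$ over $O$ is at most
\[
\Lambda\sqrt{|O|\,E}\ \le\ \ell:=2\Lambda^3E/\delta .
\]

Call a component of $O$ \emph{long} if $\gamma$ has length greater than $\delta$ on it. There are at most $\ell/\delta$ long components, and their complement in $[0,\rho]$ consists of at most $\ell/\delta+1$ closed intervals. Let $I$ be one of these. We claim that $\gamma(I)$ has diameter at most $1+2\delta$.

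This is clear if $I\subset O$. Otherwise every point of $\gamma(I)$ is within $\delta$ of $\gamma(I\setminus O)$. Given two points of $I\setminus O$, divide the interval between them into closed subintervals whose images have diameter at most $\delta$. In each subinterval mark the first and the last point not in $O$, if there are any. Two consecutive marked points either lie in one subinterval or are the ends of a component of $O$ that is not long. Their images therefore form a $\delta$-chain in $F_\delta$. By Lemma \ref{lem:chains} the set $\gamma(I\setminus O)$ has diameter at most $1$, and the claim follows.

Consequently $\gamma$ has diameter at most
\[
R_2=\ell+(\ell/\delta+1)(1+2\delta),
\]
and the path $u(\cdot,t_0)=\varphi_{t_0}\circ\gamma$ has diameter at most $\Lambda R_2$. Every piece meets $[0,\rho]\times\{t_0\}$. By Lemma \ref{lem:local} we may take $R=\Lambda R_2+2R_1$.
\end{proof}

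\subsection{Proof of Theorem \ref{thm:net}}

Let $p$ be a point of a leaf $L\subset K$. For each positive integer $\rho$, Proposition \ref{prop:exist} gives a stable solution of area zero through $p$. Let $u_\rho$ be its principal component. By (\ref{eq:energy}) and Proposition \ref{prop:diameter}, the image of $u_\rho$ lies in the closed ball of radius $R$ about $p$. This ball is a compact subset of $L$.

Since the energy is at most $E_0$, there is $s_\rho\in[0,\rho]$ such that the loop $x_\rho=u_\rho(s_\rho,\cdot)$ satisfies
\[
\int_0^1\bigl|\dot x_\rho-X_{H_t}(x_\rho)\bigr|^2\,dt\le E_0/\rho .
\]
By the Arzel\`a--Ascoli theorem a subsequence converges uniformly in $L$ to a loop $x$. Passing to the limit in the integrated equation in local charts shows that $\dot x=X_{H_t}(x)$. Each $x_\rho$ bounds a disc in $L$, namely a half of the sphere $u_\rho$, so $x$ is contractible in $L$. Thus $x(0)$ is a contractible fixed point within distance $R$ of $p$. \qed

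\section{Counting fixed points}

A leaf $L$ of dimension $2n$ is \emph{semipositive} if there is no $A\in\pi_2(L)$ with $\omega(A)>0$ and $3-n\le c_1(A)<0$. A fixed point $x\in L$ is \emph{nondegenerate} if $1$ is not an eigenvalue of $d\varphi$ on $T_xL$.

\begin{theorem}\label{thm:betti}
Let $K$ be as in Theorem \ref{thm:net}. There is a constant $R$ with the following property. Let $L\subset K$ be a semipositive leaf whose contractible fixed points are nondegenerate, and let $D\subset L$ be a compact domain. Then the number of contractible fixed points within distance $R$ of $D$ is at least the rank of
\[
H_*(D;\Z_2)\longrightarrow H_*(L;\Z_2).
\]
\end{theorem}

\begin{proof}
We factor an intersection pairing through the periodic orbits, as in \cite{PSS}. Proposition \ref{prop:diameter} keeps the whole construction in a compact set.

\smallskip
\emph{Caps.} A \emph{left cap} is a finite energy solution of (\ref{eq:floer}) on the plane $\{-\infty\}\cup(\R\times S^1)$, with $b(s)$ in place of $\beta_\rho(s)$. A \emph{right cap} is defined in the same way on $(\R\times S^1)\cup\{+\infty\}$, using $b(-s)$. The proofs of Lemma \ref{lem:local} and Proposition \ref{prop:diameter} apply to caps of energy at most $E_0+1$. Such a cap therefore stays in a compact set. By nondegeneracy it converges at its cylindrical end to a contractible periodic orbit.

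The same proofs apply to all sufficiently small perturbations of $J$ and $H$, and of the equation over the two discs. For Lemma \ref{lem:chains}, note that if $\varphi'$ is $\delta/2$-close to $\varphi$ on $L$, then the set $F_{\delta/2}$ of $\varphi'$ is contained in the set $F_\delta$ of $\varphi$. We choose $R$ so large that it bounds the diameter of all these solutions and caps.

If a left cap $v_-$ and a right cap $v_+$ converge to the same orbit, the computation that gave (\ref{eq:energy}) gives
\begin{equation}\label{eq:caps}
E(v_-)+E(v_+)\le\omega(v_-)+\omega(v_+)+E_0 ,
\end{equation}
where $\omega(v_\pm)=\int v_\pm^*\omega$. After a small perturbation, (\ref{eq:energy}) and (\ref{eq:caps}) hold with $E_0+1$ in place of $E_0$.

\smallskip
\emph{Cycles.} Let $r$ be the rank in the statement. Choose homogeneous classes $a_1,\dots,a_r\in H_*(D;\Z_2)$ which are independent in $H_*(L;\Z_2)$. Let $N\subset L$ be a compact domain whose interior contains the closed $(2R+1)$-neighborhood of $D$. The $a_i$ are independent in $H_*(N;\Z_2)$. By Lefschetz duality there are homogeneous classes $c_j\in H_*(N,\partial N;\Z_2)$ with $a_i\cdot c_j=\delta_{ij}$.

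By Thom's theorem we may represent $a_i$ by a smooth map $f_i\colon A_i\to D$ from a closed manifold, and $c_j$ by a smooth map $g_j\colon(C_j,\partial C_j)\to(N,\partial N)$ from a compact manifold. We take these maps in general position.

Let $\mathcal P$ be the set of contractible periodic orbits $x$ with $x(0)$ within distance $R$ of $D$. It is finite, by compactness and nondegeneracy. We must show that $\#\mathcal P\ge r$.

\smallskip
\emph{Moduli spaces.} We use three kinds of solutions:
\begin{enumerate}
\item[(i)] left caps of energy at most $E_0+1$, with a point $q\in A_i$ such that $v_-(-\infty)=f_i(q)$;
\item[(ii)] right caps of energy at most $E_0+1$ that converge to an orbit in $\mathcal P$, with a point $q'\in C_j$ such that $v_+(+\infty)=g_j(q')$;
\item[(iii)] pairs $(\rho,u)$, where $\rho\ge-2$ and $u$ solves (\ref{eq:floer}) with $\omega(u)\le0$, with points $q,q'$ such that $u(-\infty)=f_i(q)$ and $u(+\infty)=g_j(q')$.
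\end{enumerate}
The caps in (i) converge to orbits in $\mathcal P$. By (\ref{eq:energy}) and the diameter bound, all three kinds of solutions lie in the $2R$-neighborhood of $D$, and so do all their broken and bubbled limits. They never meet $\partial N$.

We are thus dealing with solutions of bounded energy in a fixed compact subset of a semipositive manifold. For these, the transversality, compactness and gluing theorems of \cite{HS,PSS} (see also \cite[Chapter 12]{MS}) give the following. Make a generic small perturbation of the data which keeps the contractible periodic orbits in $N$, and which leaves the equation holomorphic at $\rho=-2$. Then there are finitely many rigid solutions of types (i) and (ii). The one-dimensional part of the space (iii), in each homology class, is a manifold which is compact apart from its ends at $\rho\to\infty$. Its boundary consists of the rigid solutions at $\rho=-2$. Its ends correspond bijectively to the pairs of a rigid left cap and a rigid right cap with a common orbit and the given total class. By (\ref{eq:caps}), both caps in such a pair have energy at most $E_0+1$, so they are of types (i) and (ii).

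At $\rho=-2$ a solution is a holomorphic sphere of area at most zero, hence a constant. The number of rigid solutions there is $a_i\cdot c_j=\delta_{ij}$ modulo $2$.

\smallskip
\emph{The count.} Let $\Z_2[T^{\R}]$ be the ring of finite sums of real powers of $T$. It is an integral domain. For $x\in\mathcal P$ put
\[
\Phi_{ix}=\sum_{v_-}T^{\omega(v_-)},\qquad\Psi_{xj}=\sum_{v_+}T^{\omega(v_+)},
\]
where the sums run over the rigid solutions of types (i) and (ii) that converge to $x$. The terms of $(\Phi\Psi)_{ij}$ with exponent at most zero count exactly the ends of the space (iii). By the previous step they add up to $\delta_{ij}$.

So $\Phi\Psi$ is the $r\times r$ identity matrix plus a matrix all of whose terms have positive exponent. Its determinant has constant term $1$, so it has rank $r$ over the field of fractions. Since $\Phi$ has $\#\mathcal P$ columns, $\#\mathcal P\ge r$.
\end{proof}

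Exhausting $L$ by compact domains gives Arnold's bound on $L$ itself.

\begin{theorem}\label{thm:total}
Under the hypotheses of Theorem \ref{thm:betti}, the leaf $L$ contains at least $\sum_i\dim H_i(L;\Z_2)$ contractible fixed points.
\end{theorem}

When this sum is infinite, Theorem \ref{thm:betti} gives more information, because $R$ does not depend on $D$. The number of fixed points in the ball of radius $\tau+R$ about a point of $L$ is at least the dimension of the subspace of $H_*(L;\Z_2)$ carried by any domain in the ball of radius $\tau$.

\section{$b^m$-symplectic manifolds}\label{sec:bm}

We end by returning to the structures of \cite{GMW}. Let $(M,\Pi)$ be a closed $2n$-dimensional Poisson manifold which is symplectic away from a nonempty closed hypersurface $Z$, and which near each point of $Z$ has the form
\[
\Pi=x_1^m\,\partial_{x_1}\wedge\partial_{y_1}+\sum_{i=2}^n\partial_{x_i}\wedge\partial_{y_i}.
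\]

In the setting of \cite{GMW} with $m$ even, one fixed point can be found by desingularization. The desingularized bivector fields converge to $\Pi$ in the $C^1$-topology, so their Hamiltonian flows converge uniformly, and a limit of their fixed points is a fixed point of $\varphi$. This argument does not say where the fixed point lies, and it is not available for odd $m$.

The hypersurface $Z$, on the other hand, is a closed union of uncountably many leaves of dimension $2n-2$. These need not be compact; see \cite{GMP}. Theorems \ref{thm:net}, \ref{thm:existence} and \ref{thm:betti} apply to each component of $Z$ and give the following.

\begin{theorem}
For every $m\ge1$, a Hamiltonian diffeomorphism of a closed $b^m$-symplectic manifold has uncountably many fixed points on each component of $Z$. If no leaf of that component contains a continuum of fixed points, then each of its leaves contains a contractible fixed point. If moreover $\dim M\le8$, the bound of Theorem \ref{thm:betti} holds on each of its leaves whose contractible fixed points are nondegenerate.
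\end{theorem}

\subsection{Two examples}

In both examples the coordinates are taken modulo $2\pi$, and $H=\cos x$.

\smallskip
\emph{Example 1.} On $T^2$ take the $b^m$-symplectic structure $\Pi=\sin^m\!x\;\partial_x\wedge\partial_y$. The Hamiltonian vector field is $\pm\sin^{m+1}\!x\;\partial_y$, so the fixed point set of $\varphi$ is exactly $Z=\{\sin x=0\}$. The two open leaves contain no fixed point. Hence the closure cannot be omitted in Theorem \ref{thm:existence}\,a). Here no leaf contains a continuum of fixed points, since the leaves in $Z$ are points. So the assumption of equal dimension cannot be omitted in Theorem \ref{thm:net}.

\smallskip
\emph{Example 2.} On $T^3$ take the regular Poisson structure
\[
\Pi=(\sin^m\!x\;\partial_x+\partial_z)\wedge\partial_y .
\]
It has two compact leaves, $\{x=0\}$ and $\{x=\pi\}$, and all its other leaves are cylinders spiraling onto these. The Hamiltonian vector field is again $\pm\sin^{m+1}\!x\;\partial_y$. The two compact leaves are fixed pointwise, and no cylinder contains a fixed point. Hence the hypothesis on continua cannot be omitted in Theorem \ref{thm:net}, even for regular Poisson structures.

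\end{document}
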